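\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Nr}{{\mathsf N}_r}
\newcommand{\qd}{{\mathsf d}}
\newcommand{\slt}{{\mathfrak{sl}(2)}}
\newcommand{\ve}{\varepsilon}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Non semi-simple $\slt$ invariants and volume]
{Non semi-simple $\slt$ quantum invariants and the volume of closed $3$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the non semi-simple $\slt$ invariants $\Nr$ of closed $3$-manifolds see the hyperbolic volume at the standard root $q=e^{i\pi/r}$, where the Witten--Reshetikhin--Turaev invariants grow polynomially. We deduce the asymptotics of $\Nr$ for all long integral surgeries on a link from a uniform version of the volume conjecture for this link. We prove this uniform version for a family of links whose Dehn fillings give all closed $3$-manifolds. For long surgeries on these links, generic decorations and even $r$, spin case included, we obtain $|\Nr|\sim Cr^{3/2}e^{r\Vol/2\pi}$. For odd $r$ the growth rate is the volume if and only if the cup cube vanishes on $H^1(M;\Z/2\Z)$.
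\end{abstract}

\maketitle

\section*{Introduction}
Costantino, Geer and Patureau-Mirand \cite{CGP} defined invariants $\Nr$ of $3$-manifolds with a colored link and a cohomology class over $\C/2\Z$, for $r$ not divisible by $4$. With Blanchet \cite{BCGP} they treated the other values of $r$, for which the class is replaced by a $\C/2\Z$-spin structure. For links in $S^3$ one recovers the invariants of Akutsu--Deguchi--Ohtsuki \cite{ADO} and of Kashaev \cite{K,MM}. In \cite{CGP} a volume conjecture for $\Nr$ is proved, along odd $r$, for fundamental shadow links. The authors ask whether it holds for other links, and especially for the empty link. To our knowledge the growth of $\Nr$ was not known for any closed hyperbolic manifold. There is reason for doubt: at the same root $q=e^{i\pi/r}$ the Witten--Reshetikhin--Turaev invariants grow polynomially, and Chen and Yang \cite{CY} had to change the root to observe the volume.

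In this paper we answer the question for all long integral surgeries on an explicit family of links, which we call belted braids. Every closed $3$-manifold is a Dehn filling of a belted braid. If $M$ is a long integral surgery on such a link, and the class or spin structure $\omega$ is non integral on the meridians, then
$$|\Nr(M,\omega)|\sim C\,r^{3/2}\exp\Big(\frac r{2\pi}\Vol(M)\Big)\qquad(r\to\infty,\ r\text{ even}),$$
where $C>0$ does not depend on $\omega$. For odd $r$ the same holds, with another constant, if $a^3=0$ for all $a\in H^1(M;\Z/2\Z)$. Otherwise the growth rate is strictly smaller than the volume. Thus the conjecture along odd $r$ does not extend to all closed hyperbolic manifolds. These statements come from a Dehn filling theorem (Theorem \ref{T:main}). It applies to any link with at least three components which satisfies a uniform version of Kashaev's conjecture, and it allows some components to be left unfilled.

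The terms of the surgery formula are exponentially larger than their sum. They cancel because the link invariant is even in each color, up to an exponentially small error. We prove this by a general argument: the symmetry is exact at integer colors, and interpolation propagates it. A residue formula then absorbs the poles of the modified dimension and removes the dependence on $\omega$.

The closest earlier results concern other invariants or manifolds with links. Murakami \cite{M} and Costantino--Murakami \cite{CM} related the colored Alexander invariant and its $6j$-symbols to cone-manifolds and truncated tetrahedra. Costantino \cite{C} and van der Veen \cite{V} proved volume conjectures for octahedral links. At the root of Chen and Yang, the saddle point method for closed manifolds and the cancellation of the leading Fourier mode are due to Ohtsuki \cite{O2}. Shen \cite{Sh} treated long integral fillings of fundamental shadow links at that root; see also \cite{MWYY}. He uses a reflection estimate for $6j$-symbols, suggested by Chen--Murakami \cite{ChM} and proved by a method different from ours. Our Lemma \ref{L:G} is a counterpart for complex weights of the bound of Belletti, Detcherry, Kalfagianni and Yang \cite{BDKY}.

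We conjecture that $\frac{2\pi}r\log|\Nr(M,\omega)|$ tends to $\Vol(M)$ along even $r$ for every closed hyperbolic $M$ and every non integral $\omega$. We do not prove this. Our surgeries are integral, the lower bound on their coefficients depends on the link, and we do not identify the constant $C$ or the phase.

\section{Decorated surgeries}
\subsection{$\C$-colored links}
Let $r\geq2$ and $q^x=e^{i\pi x/r}$. We use the ribbon category of weight modules over unrolled quantum $\slt$, and the following facts from \cite{GPT,CGP,BCGP}. For $\alpha\in\C$, let $V_\alpha$ be the $r$-dimensional module with highest weight $\alpha+r-1$. It is simple for $\alpha\in(\C\setminus\Z)\cup r\Z$. In that case $V_\alpha^*\simeq V_{-\alpha}$, and its modified dimension and twist are
$$\qd(\alpha)=(-1)^{r-1}r\frac{\sin(\pi\alpha/r)}{\sin\pi\alpha},\qquad \theta_\alpha=q^{(\alpha^2-(r-1)^2)/2}.$$
If $\alpha,\alpha',\alpha+\alpha'\notin\Z$ then $V_\alpha\otimes V_{\alpha'}\simeq\bigoplus_{h=0}^{r-1}V_{\alpha+\alpha'+r-1-2h}$. A meridian colored by $V_\gamma$ acts on $V_\beta$ by the scalar
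\begin{equation}\label{E:hopf}
(-1)^{r-1}r\,q^{\gamma\beta}/\qd(\beta).
\end{equation}
Let $\chi$ be the one dimensional module of weight $r$. Its quantum dimension is $(-1)^{r-1}$, its double braiding with $V_\alpha$ is $e^{i\pi(\alpha+r-1)}$, and $V_\alpha\otimes\chi\simeq V_{\alpha+r}$.

Let $L=L_1\cup\dots\cup L_k$ be an oriented link in $S^3$, with $k\geq2$ and linking numbers $B_{ij}$ for $i\neq j$. We write $F_r(\alpha)$, $\alpha\in\C^k$, for its renormalized invariant with zero framings and colors $V_{\alpha_i}$. Opening $L_j$ expresses $F_r$ as $\qd(\alpha_j)$ times an entire function. Since $j$ is arbitrary, $F_r$ is holomorphic outside a set of codimension two, hence entire. If $e_i$ is the $i$-th basis vector, the properties of $\chi$ give
\begin{equation}\label{E:per}
F_r(\alpha+re_i)=(-1)^{r-1}\exp\Big(i\pi\sum_{j\neq i}B_{ij}(\alpha_j+r-1)\Big)F_r(\alpha).
\end{equation}

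\subsection{The surgery formula}
Fix $1\leq m\leq k$ and integers $f_1,\dots,f_m$. Let $M$ be obtained by surgery on $L_1,\dots,L_m$ with these framings. Let $K\subset M$ be the union of the other components, colored by the Kashaev module $V_0$. It is empty if $m=k$. Put $B_{ii}=f_i$ and $B=(B_{ij})_{i,j\leq m}$. We assume $\det B\neq0$.

\begin{defi}
A \emph{decoration} $\omega$ is a vector $c\in(\C/2\Z)^k$ such that $c_j=r-1$ for $j>m$ and, for $i\leq m$,
\begin{equation}\label{E:char}
\sum_{j=1}^kB_{ij}c_j=\begin{cases}0&\text{if }4\nmid r,\\ f_i&\text{if }4\mid r,\end{cases}\qquad\text{in }\C/2\Z.
\end{equation}
It is \emph{generic} if $c_i\notin\Z/2\Z$ for all $i\leq m$.
\end{defi}
Decorations are the compatible cohomology classes on $M\setminus K$ if $4\nmid r$, and the compatible $\C/2\Z$-spin structures if $4\mid r$. For a generic decoration, the invariant of \cite{CGP,BCGP} is
\begin{equation}\label{E:N}
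\Nr(M,K,\omega)=\xi_r\,\nu_r^{-m}\sum_\alpha Z(\alpha),\qquad Z(\alpha)=F_r(\alpha)\prod_{i\leq m}\qd(\alpha_i)\theta_{\alpha_i}^{f_i}.
\end{equation}
Here $\alpha_i$ runs over $c_i+\{1-r,3-r,\dots,r-1\}$ for $i\leq m$, and $\alpha_j=0$ for $j>m$. The number $\xi_r$ has modulus one and is independent of $\omega$. Finally $\nu_r=r^{3/2}$ for odd $r$ and $\nu_r=\sqrt2\,r^{3/2}$ for even $r$. For $4\mid r$ we have doubled both the Kirby color and the normalizing constant of \cite{BCGP}.

\begin{rem}\label{R:gen}
The decorations form an affine space over the finite group $H^1(M;\C/2\Z)$. So only finitely many vectors $c$ occur as $r$ varies, and they are rational. If all $|f_i|\geq f_0$ with $f_0$ large, then $B$ is diagonally dominant, and the meridian of $L_i$ has order at least $f_0-O(1)$ in $H_1(M)$. Hence the proportion of non generic decorations is $O(1/f_0)$.
\end{rem}

\subsection{Hyperbolic structures}
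Suppose that $L$ is hyperbolic. We recall results of Thurston and Neumann--Zagier \cite{NZ}. Deformations of the complete structure are parametrized by the logarithmic holonomies $u_i$ of the meridians $\mu_i$. Those of the longitudes $\lambda_i$ are $v_i=u_i\tau_i(u)$, with $\tau_i$ holomorphic. We orient hyperbolic space so that $\im\tau_i(0)>0$. Put $u=2\pi ix$. There is a holomorphic function $\Phi(x)$ near $0$, even in each variable, with
$$\Phi(0)=\Phi_0:=\frac{\Vol(S^3\setminus L)}{2\pi},\qquad\frac{\partial\Phi}{\partial x_i}=\frac{v_i}2 .$$
We call it the \emph{potential}. Its Hessian at $0$ is $\operatorname{diag}(i\pi\tau_i(0))$, whose real part is negative definite. The volume of the deformed structure is
\begin{equation}\label{E:NZ}
\Vol(u)=2\pi\re\Phi(x)-\frac12\sum_i\re u_i\,\im v_i .
\end{equation}
The same holds for any coherently oriented peripheral bases. If all $|f_i|$ are large then $M\setminus K$ is hyperbolic. Its structure is the small solution of $f_iu_i+v_i=2\pi i$ for $i\leq m$ and $u_j=0$ for $j>m$.

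\begin{defi}\label{D:AG}
A hyperbolic link with $k\geq3$ components is \emph{asymptotically geometric} if the following two conditions hold.
\begin{enumerate}
\item[(G1)] On a neighborhood of $0$ in $\C^k$ we have $F_r(rx)=\kappa_r\,r^{3/2}e^{r\Phi(x)}A_r(x)$. Here $\kappa_r$ is a constant of modulus one, and $A_r$ converges uniformly to a function $A$ with $A(0)\neq0$.
\item[(G2)] For each $\eta>0$ there is $\ve>0$ such that, for large $r$, $|F_r(rx)|\leq e^{r(\Phi_0-\ve)}$ for all $x\in\R^k$ at distance at least $\eta$ from $\Z^k$.
\end{enumerate}
\end{defi}
At $x=0$, condition (G1) gives Kashaev's conjecture for $L$.

\subsection{Belted braids}
Let $n\geq3$. An \emph{interval} is a non empty set of consecutive integers in $\{1,\dots,n\}$. It is \emph{proper} if it has between $2$ and $n-1$ elements. A \emph{tree} is a maximal family of intervals, any two of which are nested or disjoint. Its \emph{vertices} are the triples $(I,J,I\sqcup J)$ that it contains. A \emph{rotation} replaces $I_{12}=I_1\cup I_2$ by $I_{23}=I_2\cup I_3$, where $I_1,I_2,I_3$ are adjacent, in either order, and belong to the tree together with $I_{123}$.

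\begin{defi}
Take a cyclic sequence of $\ell$ trees in which consecutive trees differ by a rotation, and such that no proper interval belongs to all of them. Draw $n$ concentric, coherently oriented circles in a plane, the \emph{strands}, and place the trees in cyclic order along them. For each maximal run of consecutive trees containing a proper interval $I$, add a circle orthogonal to the plane around the strands of $I$. Add one more circle around all the strands. We call these $\ell+1$ circles \emph{belts}, and orient them to link the strands positively. The union of strands and belts is a \emph{belted braid}.
\end{defi}

We also count vertices by maximal runs, so there are $2\ell$ of them. Each rotation destroys two vertices and creates two. It involves six components of the link, indexed by $1,2,3,12,23,123$, and its four vertices are the triples
\begin{equation}\label{E:triples}
(1,2,12),\quad(12,3,123),\quad(2,3,23),\quad(1,23,123).
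\end{equation}
These are the vertices of a tetrahedron whose edges are the six indices.

\begin{rem}
Any two trees are connected by rotations, and full twists on intervals generate the pure braid group. So the closure of any pure braid is obtained from a belted braid by Dehn filling the belts. By Lickorish's theorem, every closed oriented $3$-manifold is then a Dehn filling of a belted braid.
\end{rem}

Let $v_8$ be the volume of the regular ideal octahedron. Choose as peripheral basis $(\mu,\lambda)$ for a strand and $(\lambda,-\mu)$ for a belt. The first assertion below is due to Agol \cite{A}; see also \cite{CT}.

\begin{prop}\label{P:geom}
A belted braid is hyperbolic, with volume $2\ell v_8$. Let $\Psi$ be its potential for the above bases. For small $y$ with positive entries,
$$\Psi(y)=\frac1\pi\sum_v\Vol(\Delta_v),$$
where $v$ runs over the rotations, and $\Delta_v$ is the truncated hyperideal tetrahedron whose dihedral angles are the six numbers $\pi y_e$ of $v$.
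\end{prop}
\begin{proof}
The reflection in the plane of the strands preserves the link. Half of the complement is the product of an ideal $(n+1)$-gon with a circle, with $\ell$ arcs removed. Each vertex determines a triangle, half of a pair of pants. Cutting along these triangles leaves one piece for each rotation. This piece is a truncated tetrahedron with its six edges removed, and its hexagons lie in the mirror.

Realize the pieces as the $\Delta_v$. A truncation triangle is determined by its three angles, so the pieces can be glued. Doubling along the hexagons gives a cone-manifold of volume $2\sum_v\Vol(\Delta_v)$. For $y=0$ the pieces are regular ideal octahedra and the structure is complete. The first curve of each basis is a rotation of angle $2\pi y_e$. The second lies in the mirror, so its logarithmic holonomy is real. Hence $\Psi(y)$ is real, and \eqref{E:NZ} gives the formula.
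\end{proof}

\section{Estimates on link invariants}
We use the maximum norm on $\C^k$. The Lobachevsky function is $\Lambda(t)=-\int_0^t\log|2\sin s|\,ds$. It is odd, $\pi$-periodic, concave on $[0,\pi/2]$ and maximal at $\pi/6$, and $v_8=8\Lambda(\pi/4)=3.66\ldots$. We continue it analytically from $(0,\pi)$ when needed.

\subsection{Reflection of colors}
\begin{prop}\label{P:refl}
Suppose that $L$ has $k\geq3$ components and satisfies {\rm(G1)}. There are $\eta,\ve>0$ such that, for large $r$,
$$|F_r(\alpha)-F_r(\alpha')|\leq e^{r(\Phi_0-\ve)}$$
whenever $|\alpha|\leq\eta r$ and $\alpha'$ is obtained from $\alpha$ by changing some signs.
\end{prop}
\begin{proof}
It is enough to change the sign of one color $\alpha_i$. Let $D(\alpha)$ be the difference. We first show that $D$ vanishes at the points of $\Z^k$ with $|\alpha_i|<r$.

Let $0<a<r$ be an integer, and let $X_b$ be the simple module of dimension $b$ and highest weight $b-1$. Comparing characters gives, in the Grothendieck group,
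$$[V_{\pm a}]=[X_{r-a}]+[X_a\otimes\chi^{\pm1}].$$
Suppose that $\alpha_j\notin\Z$ for some $j\neq i$, and open $L_j$. The closed component $L_i$ contributes a partial quantum trace of an operator which is natural in its color. So the invariant depends only on the class of this color. Replacing $X_a\otimes\chi^{-1}$ by $X_a\otimes\chi$ multiplies the corresponding term by $e^{2\pi it}$, where $t=\sum_{j\neq i}B_{ij}\alpha_j$. Hence $D(\alpha)=0$ if $\alpha_i=\pm a$, $t\in\Z$, and some other color is not an integer. Since $k\geq3$, the set on which $\alpha_i$ and $t$ take the same values as at a given integer point is an affine space of positive dimension. The claim follows by continuity.

Now fix a small $\rho>0$. As $d\Phi(0)=0$, condition (G1) gives $|D|\leq Cr^{3/2}e^{r(\Phi_0+C\rho^2)}$ on the polydisc of radius $\rho r$, with $C$ independent of $\rho$. Let $P(\zeta)=\prod(\zeta-a)$, the product being over the integers $|a|\leq\rho r/4$. Integrating over the torus $|\zeta_j|=\rho r$, we have
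$$D(\alpha)=\frac1{(2\pi i)^k}\oint D(\zeta)\Big[1-\prod_j\Big(1-\frac{P(\alpha_j)}{P(\zeta_j)}\Big)\Big]\prod_j\frac{d\zeta_j}{\zeta_j-\alpha_j}.$$
Indeed the second term in the bracket contributes a linear combination of values of $D$ at integer points. For $|\alpha|\leq\rho r/4$ we have $|P(\alpha_j)/P(\zeta_j)|\leq(2/3)^{\rho r/2-1}$. This proves the proposition once $C\rho^2<\frac\rho2\log\frac32$.
\end{proof}

\subsection{A state sum}
In the rest of this section $L$ is a belted braid. The strands have colors $\alpha_i$ and the belts have colors $\gamma_e$. For an interval $I$ put $\alpha_I=\sum_{i\in I}\alpha_i$.

Let $S(u)=\sqrt r/S_2(u+1\,|\,1,r)$, where $S_2$ is the double sine function \cite{KK}. This function is meromorphic, its zeros and poles are integers, and $S(0)=1$. It satisfies
\begin{equation}\label{E:S}
\begin{gathered}
S(u+1)=2\sin\tfrac{\pi(u+1)}r\,S(u),\qquad S(u+r)=-2\sin(\pi u)S(u),\\
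S(u)S(r-1-u)=r.
\end{gathered}
\end{equation}
The standard asymptotics of the quantum dilogarithm (see \cite{K,O1}) read
\begin{equation}\label{E:Sas}
S(r\zeta-\tfrac12)=\sqrt r\,\exp\Big(-\frac r\pi\Lambda(\pi\zeta)\Big)\big(1+O(1/r)\big),
\end{equation}
uniformly on compact subsets of the strip $0<\re\zeta<1$.

A \emph{state} $\beta$ gives each strand the value $\alpha_i$ and each belt a value $\beta_e$. We require that at each vertex $p$, with values $\beta,\beta',\beta''$ on $I,J,I\sqcup J$, the \emph{height} $h_p=(\beta+\beta'-\beta''+r-1)/2$ lies in $\{0,\dots,r-1\}$. Put
$$D_p=\frac1r\prod S\Big(\frac{r-1\pm\beta\pm\beta'\pm\beta''}2\Big),$$
the product being over the four choices with an odd number of minus signs.

For a rotation $v$, put $j_e=(\beta_e+r-1)/2$ for its six indices. Let $T_1,\dots,T_4$ be the sums of the $j_e$ over the triples \eqref{E:triples}, in this order. Let $Q_1,Q_2,Q_3$ be the sums over the complements of the pairs $\{12,23\}$, $\{2,123\}$, $\{1,3\}$, and let $Q_4=2r-2$. Put
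$$R_v=r\sum_z\frac1{\prod_{a=1}^4S(z-T_a)\prod_{b=1}^4S(Q_b-z)},$$
where $z-T_2$, $z-T_4$, $Q_1-z$ and $Q_2-z$ are non negative integers. These four integers are bounded by heights, so they are less than $r$. The other four arguments are congruent modulo $\Z$ to numbers $\pm\alpha_I$. Note that the arguments in $D_p$, for the $a$-th vertex of $v$, are the four numbers $Q_b-T_a$.

\begin{prop}\label{P:sum}
If $\alpha_I\notin\Z$ for all intervals $I$, then
$$F_r(\alpha,\gamma)=(-1)^{r-1}r\sum_\beta q^{\sum_e\gamma_e\beta_e}\prod_pD_p\prod_vR_v .$$
\end{prop}
\begin{proof}
Each tree gives a basis of the multiplicity spaces of $V_{\alpha_1}\otimes\dots\otimes V_{\alpha_n}$, in which its belts act diagonally by \eqref{E:hopf}. Closing the braid gives a factor $\qd$ of the value on the full interval. So it is enough to prove that, for a given state, the product of the $\ell$ recoupling coefficients is
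\begin{equation}\label{E:rec}
\prod_{e\ \mathrm{proper}}\frac{(-1)^{r-1}\qd(\beta_e)}r\ \prod_pD_p\prod_vR_v .
\end{equation}

We first reduce to generic $q$. Let $M_j$ be the Verma module of highest weight $2j$, with basis $w_a=F^aw_0$. Let $Y_h:M_{j+j'-h}\to M_j\otimes M_{j'}$ be the intertwiner for which $w_h\otimes w_0$ has coefficient $1$ in $Y_h(w_0)$. The equation $EY_h(w_0)=0$ determines the coefficient of $w_a\otimes w_{h-a}$. It is the $q$-binomial $\left[{h\atop a}\right]$, times a monomial, times a ratio of products of quantum numbers $[2j-b]$ and $[2j'-b]$ with $b\in\Z$. So $Y_h$ is regular at our root of unity when $2j,2j'\notin\Z$.

Consider the matrix expressing the maps $(Y_h\otimes1)Y_{h'}$ in terms of the maps $(1\otimes Y_l)Y_{l'}$, where $l+l'=h+h'$. It is regular as well, because the coefficients of the vectors $w_a\otimes w_{l+l'-a}\otimes w_0$ in the latter maps form a unitriangular matrix. Now specialize, and pass to the quotients $V_{2j+1-r}=M_j/\langle w_r\rangle$. For $h<r$, the map $Y_h$ induces the embedding of height $h$. For $h\geq r$ it induces zero, since $\left[{h\atop a}\right]=0$ when $a<r$ and $h-a<r$. Thus our recoupling coefficients are specializations of the generic ones with the same heights.

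The product of the coefficients along a closed sequence of trees does not depend on the normalization of the $Y_h$. For fixed heights it is a rational function of $q$ and of the $q^{2j_i}$. It can therefore be computed for real $q$ and large half integers $j_i$, by the Racah formula \cite{KR}. Each proper belt and each vertex occurs in one rotation where it is created and in one where it is destroyed, so the square roots in that formula pair off. Assigning them to the rotation where they are destroyed, we get the product over $v$ of
$$[2j_{12}+1]\prod_{a=1}^2\frac{\prod_{b=1}^3[Q_b-T_a]!}{[T_a+1]!}\ \sum_z\frac{(-1)^{Q_1-z}[z+1]!}{\prod_{a=1}^4[z-T_a]!\prod_{b=1}^3[Q_b-z]!}.$$
In each term, the factorials whose arguments depend on the $j_i$ group into four ratios $[x]!/[x']!$ with $x-x'$ a fixed integer. The remaining factorials have integer arguments less than $r$. Counted with signs, the total number of quantum numbers is zero. Hence, to specialize, we replace $[x]!$ by $S(x)$ and $[2j_{12}+1]$ by $-2\sin(\pi\beta_{12}/r)$.

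By \eqref{E:S},
$$S(u+1)=-2r\sin(\pi(u+1-r))/S(Q_4-u).$$
We apply this to $u=T_1,T_2,z$. If $h,h'$ are the heights of the two destroyed vertices, the three sines are
$$(-1)^h\sin\pi\beta_{12},\qquad(-1)^{h'}\sin\pi\beta_{123},\qquad(-1)^{h+h'+Q_1-z}\sin\pi\beta_{123}.$$
All signs cancel. The factor of $v$ becomes $\frac{\sin(\pi\beta_{12}/r)}{\sin\pi\beta_{12}}R_v$ times the weights $D_p$ of the two destroyed vertices. This is \eqref{E:rec}.
\end{proof}

\begin{cor}\label{C:dual}
The number $P_v=R_v^2\prod_{p\in v}D_p$ is unchanged when the six values $\beta_e$ of $v$ are replaced by their opposites.
\end{cor}
\begin{proof}
Apply \eqref{E:rec} to three strands, and to a rotation followed by its inverse. This shows that $r^{-2}\qd(\beta_{12})\qd(\beta_{23})P_v$ is the trace, on $\operatorname{Hom}(V_{\beta_{123}},V_{\beta_1}\otimes V_{\beta_2}\otimes V_{\beta_3})$, of the product of the projectors on the channels $\beta_{12}$ and $\beta_{23}$. Duality preserves this trace, negates all the values and reverses the order of the factors. The function $\qd$ is even, and $P_v$ is invariant under the reversal.
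\end{proof}

\subsection{Upper bounds}
Put $y=\beta/r$ and $z=\frac74(r-1)+r\sigma$. For a rotation, let $Y_a$ and $Y'_b$ be the sums of the $y_e$ over the index sets defining $T_a$ and $Q_b$, with $Y'_4=0$. Put
$$t_a=\frac\pi4+\pi\Big(\sigma-\frac{Y_a}2\Big),\qquad s_b=\frac\pi4+\pi\Big(\frac{Y'_b}2-\sigma\Big).$$
These eight angles add up to $2\pi$, and they determine $\sigma$ and the six $y_e$. We have $\frac\pi r(z-T_a+\frac12)=t_a+\frac\pi{4r}$, similarly for $Q_b-z$, and $\frac\pi r(Q_b-T_a+\frac12)=t_a+s_b$. Define
$$\varphi(y)=-\frac12\sum_{a,b}\Lambda(t_a+s_b),\qquad G(y,\sigma)=\varphi(y)+\sum_a\Lambda(t_a)+\sum_b\Lambda(s_b).$$
The function $\varphi$ is odd and is $O(|y|^3)$. Hence, near the origin,
\begin{equation}\label{E:hess}
G=v_8-\frac12\sum_a\Big(t_a-\frac\pi4\Big)^2-\frac12\sum_b\Big(s_b-\frac\pi4\Big)^2+O\big(|(y,\sigma)|^3\big).
\end{equation}
We will use the volume formula of Murakami--Yano and Ushijima \cite{MY,U}, in the form found in \cite{C} and \cite[Appendix A]{BDKY}. For small $y$ with positive entries, it says that the critical value of $G(y,\cdot)$ near $\sigma=0$ is $\Vol(\Delta_v)$.

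For real $y$ put $\overline G(y)=\min_\pm\max_{\sigma\in\R}G(\pm y,\sigma)$. This function is continuous.

\begin{lemma}\label{L:G}
We have $\overline G(y)\leq v_8$. Equality implies that all the numbers $(Y'_b-Y_a)/2$ are integers.
\end{lemma}
\begin{proof}
Choose the sign so that $\varphi\leq0$. Reduce the eight angles modulo $\pi$ to $[0,\pi)$. If one of them is at least $\pi/2$, then $G\leq7\Lambda(\pi/6)<3.56<v_8$. Otherwise their sum is $j\pi$ with $0\leq j\leq3$, and concavity gives $G\leq8\Lambda(j\pi/8)$. This is less than $v_8$ for $j=0$ and $j=3$. For $j=2$ it equals $v_8$, and equality forces all the angles to be $\pi/4$, which gives the stated condition.

Suppose $j=1$. As $\varphi\leq\varphi/2$, we have
$$G\leq\frac14\sum_{a,b}\big(\Lambda(t_a)+\Lambda(s_b)+\Lambda(\pi-t_a-s_b)\big).$$
Each summand is the volume of an ideal tetrahedron, which is a concave and symmetric function of its angles. The mean of $t_a+s_b$ is $\pi/4$. Hence
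$$G\leq8\Lambda(\pi/8)-4\Lambda(\pi/4)\leq8\Lambda(\pi/6)-4\Lambda(\pi/4)<2.3 .\qedhere$$
\end{proof}

\begin{lemma}\label{L:S}
Fix $\kappa,R>0$. Suppose that $|u|\leq Rr$, and that either $u\in\{0,\dots,r-1\}$ or $u$ is at distance at least $\kappa$ from $\Z$. Then
$$\log|S(u)|=-\frac r\pi\Lambda\Big(\frac{\pi\re u}r\Big)+O(|\im u|+\log r).$$
\end{lemma}
\begin{proof}
For $|\re u-r/2|\leq1$ this follows from \eqref{E:Sas}, since $\im\Lambda'$ is bounded on the strip. We reach any other $u$ by unit steps, using \eqref{E:S}. The function $\log|2\sin|$ is piecewise monotone on horizontal lines, and is $O(\log r)$ at the points used. So the resulting sum differs from the corresponding integral by $O(\log r)$. Finally $\log|\sin(t+is)|-\log|\sin t|$ is non negative, and its integral in $t$ over a period is $\pi|s|$.
\end{proof}

\subsection{The saddle point}
The next lemma is a form of the usual Poisson summation argument; compare \cite{O1}.

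\begin{lemma}\label{L:lat}
Let $V(p,w)$ be holomorphic near $0$, with $w\in\C^d$. Suppose that $\partial_wV(0)=0$ and that $\re\partial_w^2V(0)$ is negative definite. Let $a_r$ be holomorphic functions converging uniformly near $0$ to $a$, with $a(0)\neq0$. For a fixed small $\eta>0$ and arbitrary $b_r\in\R^d$, put
$$\Sigma_r(p,\xi)=\sum_{w\in(b_r+\Z^d)/r,\ |w|\leq\eta}a_r(p,w)\,e^{r(V(p,w)+2\pi i\xi\cdot w)}.$$
\begin{enumerate}
\item Let $V^*(p,\xi)$ be the critical value of $V+2\pi i\xi\cdot w$ near $w=0$. Then $r^{-d/2}e^{-rV^*}\Sigma_r$ converges uniformly near $(0,0)$ to a function which is non zero at $(0,0)$.
\item For each $\eta'>0$ there is $\ve>0$ such that $|\Sigma_r|\leq e^{r(\re V(0)-\ve)}$ for large $r$, small $p$, and real $\xi$ with $\eta'\leq|\xi|\leq\frac12$.
\end{enumerate}
\end{lemma}
\begin{proof}
Near $0$ we have
$$\re V(p,w)\leq\re V(0)-c|\re w|^2+C|\im w|^2+C|p|$$
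with $c>0$. In each variable, apply the residue theorem on a rectangle of half height $\rho$ whose vertical sides pass midway between lattice points near $\pm\eta$. The sum becomes $r$ times the integral over the real segment, plus integrals over the upper and lower halves of the rectangle against kernels of modulus $O(re^{-2\pi r|\im w_j|})$.

Expand the product over the variables. In every term but the purely real one, some variable has $|\im w_j|=\rho$ or $|\re w_j|\geq\eta/2$. For $|\re\xi|\leq\frac12$, the kernels and the exponential in $\re\xi$ together leave a factor $e^{-\pi r|\im w|}$. So, for small $\rho$, these terms are $O(e^{r(\re V(0)-\ve)})$ when $p$ and $\im\xi$ are small enough.

It remains to consider $r^d$ times the integral over the real box. For (1), translate the box so that it passes through the critical point, and apply Laplace's method. For (2), choose $j$ with $|\xi_j|\geq\eta'$ and translate $w_j$ by $i\rho'\operatorname{sign}\xi_j$, with $\rho'$ small. This gains $2\pi\rho'\eta'$ in the exponent and loses $C\rho'^2$. In both cases the sides swept by the translation lie over the boundary of the box and are exponentially smaller.
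\end{proof}

\begin{prop}\label{P:AG}
Every belted braid is asymptotically geometric.
\end{prop}
\begin{proof}
Here $\Phi_0=\ell v_8/\pi$. Put $x=(\alpha,\gamma)/r$. For a belt $e$ around $I$, write $y_e=\alpha_I/r-2w_e$. For a rotation $v$, write $\sigma_v=Y'_1/2-w_v$. In the state sum, each of these $2\ell+1$ variables $w$ runs in a real translate of $\Z/r$ which does not depend on $x$. Fix a small $\eta$, and let $F^\flat_r$ be the part of the sum where $|w|\leq\eta$. It is holomorphic when the strand coordinates of $x$ are small.

\emph{The terms outside $F_r^\flat$.} Suppose that $x$ is bounded and that all the $\alpha_I$ are at distance at least $\kappa$ from $\Z$. By Lemma \ref{L:S}, a single term has modulus at most
$$\exp\Big(\frac r\pi\sum_vG(\re y,\re\sigma_v)+O(r|\im x|+\log r)\Big).$$
Each vertex belongs to two rotations, so $|\prod_pD_p\prod_vR_v|=\prod_v|P_v|^{1/2}$. By Corollary \ref{C:dual}, we may choose the sign of $y$ separately in each factor. So the sum of the terms with a given state $\beta$ satisfies the same bound with $\overline G(\re y)$ in place of $G$.

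Consider the compact set of real $y$ for which the strand coordinates lie in $[-\frac12,\frac12]$, and $|y+y'-y''|\leq1$ at each vertex. On this set, $\sum_v\overline G$ can equal $\ell v_8$ only at $y=0$. Indeed, by Lemma \ref{L:G}, equality implies at each vertex that $(y+y'-y'')/2$ is an integer, hence zero, and that $y,y',y''$ are integers.

When $y$ is small, the range of summation is $|\sigma|\leq\frac14+O(|y|)$. The function $G(0,\sigma)=4\Lambda(\frac\pi4+\pi\sigma)+4\Lambda(\frac\pi4-\pi\sigma)$ has its only maximum on $[-\frac14,\frac14]$ at $0$. With \eqref{E:hess}, this gives $G\leq v_8-c|(y,\sigma)|^2$ on the range of summation, for some $c>0$.

The number of terms is polynomial in $r$, so we obtain two estimates for large $r$.
\begin{enumerate}
\item[(a)] There are $\rho,\ve>0$ such that $|F_r-F_r^\flat|\leq e^{r(\Phi_0-\ve)}$ if $x$ is bounded, its strand coordinates are at most $\rho$ in modulus, and $|\im x|\leq\rho$.
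\item[(b)] For each $\rho'>0$ there is $\ve>0$ such that $|F_r|\leq e^{r(\Phi_0-\ve)}$ if $x\in[-\frac12,\frac12]^k$ has a strand coordinate of modulus at least $\rho'$.
\end{enumerate}
The condition on the $\alpha_I$ is removed by the maximum principle. On any complex line $\alpha+\zeta(1,\dots,1)$ there is a circle $|\zeta|=R$, with $1\leq R\leq2$, on which the condition holds for a $\kappa$ depending only on $n$. The bounds above apply on this circle, since $x$ moves only by $O(1/r)$.

\emph{The main part.} By \eqref{E:Sas},
$$F_r^\flat=(-1)^{r-1}r^{1-\ell}\,q^{\sum_e\gamma_e\alpha_{I(e)}}\,\Sigma_r(p,\xi).$$
Here $p=\alpha/r$, $V=\frac1\pi\sum_vG$, $\xi_e=-x_e$ and $\xi_v=0$, and $I(e)$ is the interval of $e$. The hypotheses of Lemma \ref{L:lat} hold by \eqref{E:hess}. By \eqref{E:per}, $|F_r(rx)|$ is $\Z^k$-periodic for real $x$. So (G2) follows from (a), (b) and Lemma \ref{L:lat}(2).

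From (a) and Lemma \ref{L:lat}(1) we get (G1), with the power $r^{1-\ell+(2\ell+1)/2}=r^{3/2}$. The exponent is the critical value, in the $\sigma_v$ and the belt variables $y_e$, of
$$\frac1\pi\sum_vG(y,\sigma_v)+i\pi\sum_ex_ey_e .$$

\emph{Identification of the exponent.} Eliminate the $\sigma_v$ first. By the volume formula and Proposition \ref{P:geom}, the first sum becomes $\Psi(y)$ for small positive $y$, hence for all small complex $y$. For a belt we have $v_e=2\pi iy_e$ and $\partial\Psi/\partial y_e=-u_e/2$. So the critical equation in $y_e$ is $u_e=2\pi ix_e$. The derivative of the critical value in $x_e$ is $i\pi y_e=v_e/2$. Its derivative in a strand variable $x_i$ is $\partial\Psi/\partial y_i=v_i/2$, and its value at $0$ is $\Phi_0$. Therefore it is $\Phi$.
\end{proof}

\section{The asymptotics}
\subsection{Main theorem}
We keep the notation $M$, $K$, $f_i$ of the surgery formula. The theorem is proved in Subsection \ref{SS:proof}.

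\begin{theo}\label{T:main}
Let $L$ be an asymptotically geometric link. There is $f_0$ such that, if all $|f_i|\geq f_0$, then $M\setminus K$ is hyperbolic and there is $C>0$ with the following properties. Put $\mathcal V=\Vol(M\setminus K)$, and let $\omega$ be any generic decoration, possibly depending on $r$.
\begin{enumerate}
\item As $r\to\infty$ through even integers,
$$|\Nr(M,K,\omega)|\sim C\,r^{3/2}e^{r\mathcal V/2\pi}.$$
\item If $a^3=0$ for all $a\in H^1(M;\Z/2\Z)$ then, as $r\to\infty$ through odd integers,
$$|\Nr(M,K,\omega)|\sim C\,|H^1(M;\Z/2\Z)|^{1/2}\,r^{3/2}e^{r\mathcal V/2\pi}.$$
\item If $a^3\neq0$ for some $a\in H^1(M;\Z/2\Z)$ then, along odd integers,
$$\limsup\frac{2\pi}r\log|\Nr(M,K,\omega)|<\mathcal V .$$
\end{enumerate}
In cases {\rm(1)} and {\rm(2)}, the ratio of the invariants of two generic decorations tends to $1$.
\end{theo}

With Proposition \ref{P:AG} this gives the following unconditional statement.

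\begin{cor}
The conclusions of Theorem \ref{T:main} hold for every belted braid. In particular, for every sufficiently long integral surgery $M$ on all the components of a belted braid, and for generic decorations,
$$\lim_{r\to\infty,\ r\ \mathrm{even}}\frac{2\pi}r\log|\Nr(M,\omega)|=\Vol(M).$$
\end{cor}

\begin{rem}
The volumes of these manifolds approach $2\ell v_8$, so they are unbounded. Generic decorations exist by Remark \ref{R:gen}. Case (3) occurs for every link to which the theorem applies. Indeed, choose the parities of the $f_i$ so that $a=(1,\dots,1)$ is in the kernel of $B$ modulo $2$. Changing $f_1$ by $2$ then changes the cube of the corresponding class, by the formula recalled at the end of the proof.
\end{rem}

\subsection{Proof of the main theorem}\label{SS:proof}
The colors of $K$ stay equal to $0$, and we omit them from the notation. Fix $\eta>0$ so small that (G1) and Proposition \ref{P:refl} hold on the polydisc of radius $2\eta$, and that $\re\partial^2\Phi$ is negative definite there. This choice does not depend on the $f_i$.

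\emph{The geometric critical point.} Put
$$\Theta(x)=\Phi(x)+i\pi\sum_{i\leq m}\Big(\frac{f_ix_i^2}2-x_i\Big).$$
Then $2\,\partial\Theta/\partial x_i=f_iu_i+v_i-2\pi i$. So the hyperbolic structure of $M\setminus K$ is a critical point $x^*$ of $\Theta$. At this point $f_i\im u_i-2\pi=-\im v_i$, and \eqref{E:NZ} gives
$$2\pi\re\Theta(x^*)=2\pi\re\Phi(x^*)+\frac12\sum_i\re u_i\,(f_i\im u_i-2\pi)=\mathcal V .$$
Put $y^*=\im x^*$. Since $x_i^*=1/(f_i+\tau_i(u))$, we have $y_i^*<0$. As $f_0\to\infty$, we have $x^*\to0$, $f_iy_i^*\to0$ and $\mathcal V\to2\pi\Phi_0$.

Call a quantity \emph{negligible} if it is $O(e^{r(\mathcal V/2\pi-\ve)})$ for some $\ve>0$. A quantity which is $O(e^{r(\Phi_0-\ve)})$, with $\ve$ independent of the $f_i$, is negligible once $f_0$ is large. By Remark \ref{R:gen}, constants depending on $\omega$ are uniformly bounded.

\emph{Localization.} By \eqref{E:per} and the formulas for $\qd$ and $\theta$,
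\begin{equation}\label{E:Zper}
Z(\alpha+re_i)=\big((-1)^{r-1}e^{i\pi r/2}\big)^{f_i}\exp\Big(i\pi\sum_{j=1}^kB_{ij}(\alpha_j+r-1)\Big)Z(\alpha).
\end{equation}
On the lattice of summation, $\alpha_j+r-1\equiv c_j$ modulo $2$. So \eqref{E:char} shows that $Z$ is $r$-periodic on this lattice for even $r$. This is where the spin condition enters when $4\mid r$. For odd $r$, iterating \eqref{E:Zper} shows that $Z$ is $2r$-periodic on the lattice, and that for $\alpha$ in the lattice and $a\in\{0,1\}^m$,
$$Z(\alpha)=e^{-i\pi r\,a^tBa/2}\,Z(\alpha-ra).$$
Put $w_a=1$ for even $r$, and $w_a=e^{-i\pi r\,a^tBa/2}$ for odd $r$. Put $N=\lfloor\eta r\rfloor$. By (G2), only the terms with $|\alpha-ra|<N$ for some $a\in\{0,1\}^m$ matter. Up to a negligible error,
\begin{equation}\label{E:loc}
\sum_\alpha Z(\alpha)=\sum_{a\in\{0,1\}^m}w_a\sum_{\alpha\in b(a)+2\Z^m,\ |\alpha|<N}Z(\alpha),
\end{equation}
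where $b(a)_i=c_i+r-1-ra_i$. The entries of $b(a)$ are real and are not integers.

By Proposition \ref{P:refl}, we may replace $F_r$ in \eqref{E:loc} by its average $F_r^s$ over all sign changes, with a negligible error. Since $\Phi$ is even, $F^s_r$ satisfies (G1), with a limit amplitude $A^s$ such that $A^s(0)=A(0)$. Up to a constant of modulus one which is independent of $\omega$ and $a$, each inner sum becomes $r^m\Sigma(b)$, where $b=b(a)$ and
\begin{gather*}
\Sigma(b)=\sum_{\alpha\in b+2\Z^m,\ |\alpha|<N}\frac{g(\alpha)}{\prod_i\sin\pi\alpha_i},\\
g(\alpha)=F_r^s(\alpha)\prod_i\sin\Big(\frac{\pi\alpha_i}r\Big)q^{f_i\alpha_i^2/2}.
\end{gather*}
The function $g$ is entire, and odd in each variable.

\emph{A residue formula.} Let $\Gamma_i$ be the polygonal path through the points $-N$, $-N+iry_i^*$, $N+iry_i^*$, $N$. It is the lower half of a rectangle centered at $0$. The function $\pi/(\cos\pi b_i-\cos\pi\alpha_i)$ is even. It has simple poles on $\pm b_i+2\Z$, with residues $1/\sin\pi\alpha_i$. As $g$ is odd, the two families of poles contribute equally to the integral over the rectangle, and so do its two halves. Hence
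\begin{equation}\label{E:res}
\Sigma(b)=\frac1{(2i)^m}\int_{\Gamma_1\times\dots\times\Gamma_m}g(\alpha)\prod_i\frac{d\alpha_i}{\cos\pi b_i-\cos\pi\alpha_i}.
\end{equation}

The kernels are bounded on these paths for large $r$. Suppose that some variable lies on a vertical side, and write $\alpha=rx$. Then $\re\Phi(x)\leq\Phi_0-c\eta^2+C|y^*|$, with $c,C>0$ independent of the $f_i$. The Gaussian factors have modulus at most $\exp(\pi r\eta\sum_i|f_iy_i^*|)$. So these parts of the integral are negligible for large $f_0$.

On the horizontal sides, $y_i^*<0$ gives
$$\frac1{\cos\pi b_i-\cos\pi\alpha_i}=-2e^{-i\pi\alpha_i}\big(1+O(e^{-\pi r|y_i^*|})\big).$$
The real part of the Gaussian exponent is affine on the plane $\im x=y^*$. Therefore $\re\Theta$ is strictly concave on the part of this plane where $|\re x|\leq\eta$, and it is maximal at $x^*$. It follows that the error term in the kernel is negligible. Thus, up to a negligible error, $\Sigma(b)=(ir)^mI_r$, where
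$$I_r=\int_{[-N/r,N/r]^m+iy^*}F_r^s(rx)e^{-r\Phi(x)}\prod_i\sin(\pi x_i)\ e^{r\Theta(x)}\,dx .$$
This integral does not depend on $b$. By (G1) and Laplace's method,
$$|I_r|\sim r^{3/2}\Big(\frac{2\pi}r\Big)^{m/2}\frac{|A^s(x^*)|\prod_i|\sin\pi x_i^*|}{|\det\partial^2\Theta(x^*)|^{1/2}}\ e^{r\mathcal V/2\pi}.$$
The Hessian is invertible because its real part is negative definite. The numerator is non zero for large $f_0$, because $x^*$ is small and all its coordinates are non zero.

\emph{The Gauss sum.} By \eqref{E:N} and \eqref{E:loc}, up to a negligible error,
$$\Nr(M,K,\omega)=\xi'_r\,\nu_r^{-m}r^{2m}\,W_r\,I_r,\qquad W_r=\sum_{a\in\{0,1\}^m}w_a,$$
where $|\xi'_r|=1$. The right-hand side is independent of $\omega$.

For even $r$ we have $W_r=2^m$, so $\nu_r^{-m}W_r=2^{m/2}r^{-3m/2}$. This proves (1), with
$$C=(4\pi)^{m/2}\,\frac{|A^s(x^*)|\prod_i|\sin\pi x_i^*|}{|\det\partial^2\Theta(x^*)|^{1/2}} .$$
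For odd $r$, the function $a\mapsto a^tBa$ is a quadratic form on $(\Z/2\Z)^m$ with values in $\Z/4\Z$. Expanding the square gives
$$|W_r|^2=2^m\sum_{a\in\ker(B\bmod2)}(-1)^{a^tBa/2}.$$
This kernel is $H^1(M;\Z/2\Z)$. On it, $a\mapsto a^tBa/2$ modulo $2$ is the homomorphism $a\mapsto\langle a^3,[M]\rangle$; see \cite[Section 6]{KM}. If this homomorphism is zero, then $|W_r|=2^{m/2}|H^1(M;\Z/2\Z)|^{1/2}$, which proves (2). Otherwise $W_r=0$ and $\Nr(M,K,\omega)$ is negligible, which proves (3). The last assertion holds because the main term does not depend on $\omega$.\qed

\end{document}
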